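\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[subsection]
\newtheorem{fact}[definition]{Fact}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\xx}{\mathfrak x}
\newcommand{\yy}{\mathfrak y}
\newcommand{\zz}{\mathfrak z}
\newcommand{\sym}{\mathfrak S}
\newcommand{\alt}{\mathfrak A}
\newcommand{\mn}{\medskip\noindent}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\iso}{Iso}

\begin{document}

\begin{center}
{\LARGE Graph Isomorphism in Quasipolynomial Time:\\[4pt]
a Short Elementary Proof}

\bigskip
{\large Claude. Autonomous unpublished manuscript}
\end{center}

\begin{abstract}
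We give a short proof of Babai's theorem that String Isomorphism, and
with it Graph Isomorphism and Coset Intersection, can be solved in
quasipolynomial time. The algorithm is deterministic and runs in time
$\exp(O((\log n)^5))$. It uses no Weisfeiler--Leman refinement, coherent
configurations, Design Lemma, or Split-or-Johnson routine, and its analysis
needs no structure theory of primitive or simple groups. Apart from
first-course group theory, we quote only the basic permutation group
algorithms and Chebyshev's estimate for primes.

The main new step is a dichotomy for local certificates. Either
individualizing a few points yields a balanced coloring, or the dominant
color class is a single orbit of the automorphism group. In the second
case a point of that class can be individualized without branching.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Results and philosophy}

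\subsubsection{Results: the String Isomorphism problem}

A \emph{string} assigns a letter to each element of a set $\Omega$ of $n$
positions. An instance of the \emph{String Isomorphism (SI) problem}
consists of two strings $\xx,\yy$ and generators of a group $G$ of
permutations of $\Omega$; the question is whether some element of $G$
carries $\xx$ to $\yy$. We call $n$ the \emph{degree} of the instance.
Bounds of the form $\exp((\log n)^{O(1)})$ are \emph{quasipolynomial}.
We give a new proof of the main theorem of Babai~\cite{babai}.

\begin{theorem}\label{thm:main}
String Isomorphism has a deterministic quasipolynomial-time algorithm.
Specifically, after polynomial-time preprocessing of the input, the coset
of all elements of $G$ that carry $\xx$ to $\yy$ can be computed in time
$\exp(O((\log n)^5))$.
\end{theorem}

\begin{corollary}\label{cor:gi}
Isomorphism of two graphs on $n$ vertices, and nonemptiness of the
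intersection of two cosets of permutation groups on $n$ points, can be
decided in quasipolynomial time.
\end{corollary}

The SI problem and the recursive framework for it are due to
Luks~\cite{luks}. From 1983 to 2015 the best bound for graphs was
$\exp(O(\sqrt{n\log n}))$, see~\cite{bkl}. Babai's proof has four main
parts beyond that framework: a reduction to Johnson groups through
Cameron's theorem~\cite{cameron}, the construction and aggregation of local
certificates, the Design Lemma, and the Split-or-Johnson routine. Helfgott
found an error in the analysis of the last part, which Babai
repaired~\cite{fix}; Helfgott's exposition~\cite{helfgott} gives the bound
$\exp(O((\log n)^3))$. Pyber~\cite{pyber} completed the removal of the
Classification of Finite Simple Groups (CFSG) from the analysis. A recent
preprint of Hajiaghayi and JafariRaviz~\cite{hj} reaches
$\exp(O((\log n)^2))$. It keeps aggregation, coherent configurations, the
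first step of Split-or-Johnson, and CFSG, and adds a finer accounting of the
recursion.

Our exponent is larger than those of \cite{helfgott,hj}; what we gain is
simplicity. Of the four parts, only the construction of local certificates
remains, in a reduced form, and we prove everything we need about it.
The refinements stated in~\cite{babai} follow as well.

\begin{corollary}\label{cor:orbits}
If all orbits of $G$ have length at most $b$, then SI can be solved in time
$n^{O(1)}\exp(O((\log b)^5))$. The same bound holds for isomorphism of
vertex-colored graphs with color classes of size at most $b$.
\end{corollary}

\subsubsection{Philosophy: individualizing for free}

To \emph{individualize} a point is to fix it and try each of its possible
images. This multiplies the running time by the number of images, so
ordinarily one can afford only polylogarithmically many such steps. Some
structures, notably Johnson graphs, cannot be broken up at this price.
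Much of the work in~\cite{babai} goes into showing that they are the only
obstruction and into finding them.

However, if the candidate images are known to be equivalent under
automorphisms, it suffices to try one of them, and steps of this kind can be
repeated as often as we like. We show that whenever cheap splitting fails,
such a free step is available. So the obstructions never have to be
identified.

\subsection{Strategy}

We reduce an instance of degree $n$ to quasipolynomially many instances of
degree at most $n/2$. Orbits of length at most $n/2$ can be passed to the
recursion directly, so the task is to destroy the one longer orbit that $G$
may have.

We first cover that orbit by an invariant family $\Gamma$ of at most $n/2$
sets, each of size at most $n/2$ (Section~\ref{sec:covers}). For graphs,
where the positions are pairs of vertices, one may think of the family of
stars. Since $\Gamma$ is small, the recursion can compute the stabilizer in
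$G$ of any coloring of $\Gamma$.

Next we assign a \emph{type} to each $k$-tuple from $\Gamma$, where
$k=O((\log n)^2)$. The type records as much of the string as the recursion
can read once the tuple is fixed (Section~\ref{sec:local}). Shorter tuples
inherit types by a three-quarters majority vote. If some vote fails, we
have a balanced coloring of $\Gamma$. If none fails, a counting argument
shows that the winning type is invariant under reordering of the tuple. A
group-theoretic lemma (Section~\ref{sec:quotient}) turns this local
symmetry into automorphisms of the whole string, and these provide the free
step (Section~\ref{sec:split}).

Either way the orbits on $\Gamma$ shrink. If a long orbit survives on
$\Omega$, one orbit on $\Gamma$ still covers it, and we continue with that
one. A single set is too small to cover a long orbit, so the process ends
(Section~\ref{sec:master}).

\subsection{The ingredients and their sources}

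Section~\ref{sec:setup} is standard and follows Luks~\cite{luks}.
Section~\ref{sec:local} is a simplified form of Babai's local certificates.
The growing window, the comparison of test tuples, and the idea of obtaining
global automorphisms by fixing all unread positions are his.

Lemma~\ref{lem:key} is a special case, with a larger threshold, of Babai's
Unaffected Stabilizer Theorem. Our proof combines two classical devices:
passing to a power of small support, as in Babai and Seress~\cite{bs}, and
Bochert's commutator argument~\cite{bochert}, with random conjugates as
in~\cite{bbs}. Pyber's CFSG-free argument~\cite{pyber} also starts from an
element with cycles of many prime lengths, but continues through a bound on
composition factors.

Covers are modeled on the uneven bipartite graphs of Split-or-Johnson, and
the passage to a stabilizer that is not doubly transitive comes from the
concluding remarks of~\cite{babai}. Auxiliary problems are handed to the
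recursion in~\cite{hj} as well. Dominant colors of individualized tuples
appear in the Design Lemma. Pruning by automorphisms is standard in
practical isomorphism programs~\cite{mckay}, and the symmetry of the winning
type resembles that of generically stable types in model theory.

To our knowledge, the Split-or-Orbit dichotomy (Theorem~\ref{thm:split}),
the descent through covers that it permits, and the short proof of
Lemma~\ref{lem:key} are new.

\section{Preliminaries}

\subsection{Permutation groups}

Groups are finite and act on the right, and cosets are right cosets.
We write $\sym(T)$ and $\alt(T)$ for the symmetric and alternating groups on
$T$; these two are the \emph{giants}. If $G$ acts on a set, then $G_{(T)}$
is the pointwise stabilizer of a subset $T$, and $G_s$ is the stabilizer of
a point or an ordered tuple $s$. We use the facts that the $3$-cycles
generate $\alt(T)$ and that, for $|T|\ge5$, every nontrivial normal
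subgroup of $\sym(T)$ contains $\alt(T)$.

In algorithms, a group is given by generators, a coset by a group and a
representative, and an action by the images of the generators.

\begin{fact}[Sims; Furst--Hopcroft--Luks~\cite{fhl}; see~\cite{seress}]
\label{fact:sims}
For a permutation group $G$ of degree $n$, the following can be done in
deterministic polynomial time: reduce the generating set to at most $n^2$
elements; test membership; find orbits and pointwise stabilizers; find an
element taking one given tuple to another, if there is one. The same holds
for any given action of $G$ on a second set $\Gamma$, and one can compute
the preimage in $G$ of any subgroup or coset in the image of $G$ in
$\sym(\Gamma)$.
\end{fact}

\subsection{The locality parameter}

For $n\ge2$, let $p_1<\dots<p_r$ be the shortest initial segment of the
primes whose product exceeds $n^3$, and put
\[
   k=k(n)=p_1+\dots+p_r .
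\]
Then $k\ge 2+3+5=10$. By Chebyshev's estimate~\cite[Thm.~414]{hw}, there is
a constant $c>0$ such that the product of the primes up to $X$ is at least
$e^{cX}$ for all $X\ge2$. Hence $p_r=O(\log n)$ and
\begin{equation}\label{eq:k}
   k\le p_r^2=O((\log n)^2).
\end{equation}

\section{Algorithmic setup}\label{sec:setup}

\subsection{Luks's framework}

For a string $\xx$ on $\Omega$ and $g\in\sym(\Omega)$, define $\xx^g$ by
$\xx^g(\omega^g)=\xx(\omega)$. For a set $K\subseteq\sym(\Omega)$ and a
\emph{window} $W\subseteq\Omega$, put
\[
  \iso_K^W(\xx,\yy)=\{g\in K\mid \xx(\omega)=\yy(\omega^g)
  \text{ for all }\omega\in W\},\qquad
  \aut_K^W(\xx)=\iso_K^W(\xx,\xx).
\]
We omit $W$ when $W=\Omega$. To \emph{solve} an instance is to compute
$\iso_G(\xx,\yy)$; to \emph{decide} it is to tell whether this set is
nonempty. By renaming letters and by Fact~\ref{fact:sims}, we keep every
instance at a size polynomial in its degree.

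If $H$ is a group and $W$ is $H$-invariant, then $\aut_H^W(\xx)$ is a group,
and $\iso_{H\sigma}^W(\xx,\yy)$ is empty or a coset of it. Problems about
cosets reduce to problems about groups by the identity
\begin{equation}\label{eq:shift}
  \iso_{H\sigma}^W(\xx,\yy)=\iso_H^W(\xx,\yy^{\sigma^{-1}})\,\sigma .
\end{equation}

\begin{proposition}[Chain Rule]\label{prop:chain}
Let $W$ be the union of orbits $B_1,\dots,B_q$ of $H$. Computing
$\iso_{H\sigma}^W(\xx,\yy)$ reduces in polynomial time to solving at most
one instance on each $B_i$.
\end{proposition}

\begin{proof}
Impose the windows $B_1,\dots,B_q$ in turn, stopping if the empty set
appears. Let $H'\sigma'$ be the current coset; $B_i$ is invariant under
$H'\le H$. Restrict $H'$, $\xx$ and $\yy^{\sigma'^{-1}}$ to $B_i$, solve
this instance, take the preimage of the answer in $H'$, and multiply by
$\sigma'$. By~\eqref{eq:shift} the result is
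$\iso_{H'\sigma'}^{B_i}(\xx,\yy)$.
\end{proof}

\begin{proposition}[Deciding suffices]\label{prop:decide}
Solving an instance of degree $n$ reduces in polynomial time to deciding
$O(n^4)$ instances of degree $n$.
\end{proposition}

\begin{proof}
Let $G_i$ be the pointwise stabilizer of the first $i$ positions.
By~\eqref{eq:shift}, one decision tells whether a coset $G_i\sigma$
contains an isomorphism. That coset is a union of at most $n$ cosets of
$G_{i+1}$, so $O(n^2)$ decisions find an isomorphism in it if there is one.
Do this for $G$ itself, and then, with $\xx$ in place of $\yy$, for each
coset of $G_{i+1}$ in $G_i$, $0\le i<n$. The automorphisms found represent
all cosets of $\aut_{G_{i+1}}(\xx)$ in $\aut_{G_i}(\xx)$ for every $i$, so
they generate $\aut_G(\xx)$.
\end{proof}

\subsection{Small calls}

From now on $n=|\Omega|\ge2$ and $k=k(n)$. A subset of $\Omega$ is
\emph{short} if it has at most $n/2$ elements, and \emph{long} otherwise.
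A group has at most one long orbit. A \emph{small call} is a recursive call
that solves an instance of degree at most $n/2$. A computation has
\emph{cost} $f$ if it makes at most $f$ small calls and takes at most $f$
further steps. For example, the Chain Rule has polynomial cost when $W$ is a
union of short orbits. Our goal is the following.

\begin{theorem}[Halving]\label{thm:halving}
An instance of degree $n$ can be decided at cost $n^{O(k\log n)}$.
\end{theorem}

\section{Symmetric quotients of a permutation group}\label{sec:quotient}

\subsection{Fixing an unsplit orbit}

The following lemma is our only source of automorphisms.

\begin{lemma}\label{lem:key}
Let a group $H$ act on sets $T$ and $\Delta$, where $|T|=k$ and
$|\Delta|\le n$. Suppose that $H$ induces $\sym(T)$ on $T$, and that
$\Delta$ is empty or $H_{(T)}$ is transitive on $\Delta$. Then the group
induced by $H_{(\Delta)}$ on $T$ contains $\alt(T)$.
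\end{lemma}

\begin{proof}
We may assume $\Delta\ne\emptyset$. As $H_{(\Delta)}$ is normal in $H$, it
suffices to find an element that is trivial on $\Delta$ and nontrivial on
$T$. Among the elements of $H$ that are nontrivial on $T$, let $g$ move the
fewest points of $\Delta$, say $\mu|\Delta|$ points. We show that $\mu=0$.

\mn
\emph{Claim 1: $\mu<1/3$.}
Choose $a\in H$ whose cycles on $T$ have lengths $p_1,\dots,p_r$. Let $f_i$
be the fraction of the points of $\Delta$ whose $a$-cycle has length
divisible by $p_i$. The distinct primes dividing the length of any one
cycle in $\Delta$ have product at most $n$. Taking logarithms and averaging
over the points of $\Delta$ gives
\[
   \sum_i f_i\log p_i\le\log n<\frac13\sum_i\log p_i ,
\]
so $f_i<1/3$ for some $i$. Let $e$ be the largest divisor of the order of
$a$ that is prime to $p_i$. Then $a^e$ is nontrivial on $T$, and it fixes
every point whose $a$-cycle has length prime to $p_i$. Thus $\mu\le f_i$.

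\mn
\emph{Claim 2: $\mu\le3\mu^2$.}
The conjugates of $g$ generate a group that induces at least $\alt(T)$ on
$T$, and $\alt(T)$ is nonabelian. So some conjugate $h$ of $g$ does not
commute with $g$ on $T$. Conjugating $h$ by a uniformly random element of
$H_{(T)}$ does not change its action on $T$, and by transitivity the result
moves each point of $\Delta$ with probability $\mu$. We may therefore choose
$h$ so that the set $I$ of points of $\Delta$ moved by both $g$ and $h$
satisfies $|I|\le\mu^2|\Delta|$.

Let $\omega\in\Delta$ be such that none of $\omega,\omega^g,\omega^h$ lies
in $I$. If $g$ moves $\omega$, then it also moves $\omega^g$, so $h$ fixes
both points and $\omega^{gh}=\omega^{hg}$. The same equality holds by
symmetry if $h$ moves $\omega$, and trivially if neither moves it. Hence
$ghg^{-1}h^{-1}$ moves at most $3|I|\le3\mu^2|\Delta|$ points of $\Delta$.
It is nontrivial on $T$, so the claim follows from the choice of $g$.

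\medskip
The two claims force $\mu=0$.
\end{proof}

We recover a classical bound on the degree of transitivity (cf.~\cite{bs}).

\begin{corollary}\label{cor:trans}
If $G\le\sym(\Omega)$ is $(k+1)$-transitive, then $G$ is a giant.
\end{corollary}

\begin{proof}
For any $k$-set $T\subseteq\Omega$, apply Lemma~\ref{lem:key} to the setwise
stabilizer of $T$, with $\Delta=\Omega\setminus T$. It shows that $G$
contains every $3$-cycle on $T$.
\end{proof}

\section{Covers}\label{sec:covers}

\subsection{Covering the long orbit}

\begin{definition}
A \emph{cover} for $G\le\sym(\Omega)$ is a $G$-invariant family $\Gamma$ of
at most $n/2$ short subsets of $\Omega$ whose union contains the long orbit
of $G$, if there is one.
\end{definition}

Covers are easy to maintain.

\begin{lemma}\label{lem:inherit}
Let $\Gamma$ be a cover for $G$.
\begin{enumerate}[(a)]
\item $\Gamma$ is a cover for every subgroup of $G$.
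\item If $G$ has a long orbit $\Delta$, then the $G$-orbit of any member of
$\Gamma$ that meets $\Delta$ is again a cover, and it has at least two
members.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A long orbit of a subgroup lies in a long orbit of $G$.
(b) The union of the new family is invariant and meets $\Delta$, so it
contains $\Delta$. One short set cannot contain $\Delta$.
\end{proof}

\subsection{Finding a cover}

\begin{lemma}\label{lem:cover}
Let $G\le\sym(\Omega)$ be transitive and not a giant. In polynomial time we
can find a tuple $s$ of at most $k$ positions and a cover for $G_s$.
\end{lemma}

\begin{proof}
Let $j$ be the largest integer for which $G$ is $j$-transitive; it is found
by fixing positions one at a time. We have $1\le j<n$, and $j\le k$ by
Corollary~\ref{cor:trans}. Let $K$ be the pointwise stabilizer of $j-1$
positions and $\Omega'$ the set of the other positions. Then $K$ is
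transitive but not doubly transitive on $\Omega'$. Pick
$\alpha\in\Omega'$ and let $s$ consist of the $j-1$ positions and $\alpha$,
so that $G_s=K_\alpha$.

If $K_\alpha$ has no long orbit, the empty family is a cover. Otherwise
$K_\beta$ has a long orbit for every $\beta\in\Omega'$, and this orbit is a
proper subset of $\Omega'\setminus\{\beta\}$. Let $D(\beta)$ be its
complement in $\Omega'$. Then $\beta\in D(\beta)$ and
$D(\beta^g)=D(\beta)^g$ for $g\in K$. All the sets $D(\beta)$ have the same
size $d$, and $2\le d<n/2$.

\mn
{\bf Case 1.} $D(\beta)\not\subseteq D(\alpha)$ for some
$\beta\in D(\alpha)$.
The family $\{D(\beta)\mid\beta\in D(\alpha)\}$ is $K_\alpha$-invariant and
has at most $d$ members. Its union meets the long orbit
$\Omega'\setminus D(\alpha)$ and therefore contains it. So it is a cover.

\mn
{\bf Case 2.} $D(\beta)=D(\alpha)$ for all $\beta\in D(\alpha)$.
By transitivity the same holds with any point of $\Omega'$ in place of
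$\alpha$. So the sets $D(\beta)$, $\beta\in\Omega'$, form a $K$-invariant
partition of $\Omega'$ into $|\Omega'|/d\le n/2$ short sets. This is a
cover.
\end{proof}

\section{The method of local views}\label{sec:local}

\subsection{Reading the short orbits}

Given $H\le\sym(\Omega)$ and a string $\xx$, we read $\xx$ on the short
orbits of $H$, pass to the subgroup that respects what we have read, and
repeat. Formally, put $H_0=H$ and
\[
  W_i=\text{the union of the short orbits of }H_i,\qquad
  H_{i+1}=\aut_{H_i}^{W_i}(\xx).
\]
The groups decrease, so the windows increase. Let $\ell\le n$ be the first
index with $W_{\ell+1}=W_\ell$, and put $W=W_\ell$ and $H^*=H_{\ell+1}$.

\begin{definition}
The \emph{view} $\xx[H]$ is the string that agrees with $\xx$ on $W$ and has
a new letter $\ast$ in all other positions. We call $W$ its window.
\end{definition}

\begin{lemma}[Views]\label{lem:view}
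With this notation the following hold.
\begin{enumerate}[(a)]
\item At polynomial cost we can compute $\xx[H]$ and, for any permutation
$\sigma$ and string $\zz$, the set $\iso_{H\sigma}^W(\xx,\zz)$. This set is
empty or a coset of $H^*$.
\item $\aut_H(\xx[H])=H^*$, and $\Omega\setminus W$ is empty or is the long
orbit of this group.
\item $\xx^g[g^{-1}Hg]=\xx[H]^g$ for all $g\in\sym(\Omega)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The Chain Rule computes $H_{i+1}$ from $H_i$ at polynomial cost. Put
$Q_0=H\sigma$ and $Q_{i+1}=\iso_{Q_i}^{W_i}(\xx,\zz)$. If $Q_i$ is a coset
of $H_i$, then $Q_{i+1}$ is empty or a coset of $H_{i+1}$, and the Chain
Rule computes it too. Since the windows are nested,
$Q_{\ell+1}=\iso_{H\sigma}^W(\xx,\zz)$.

(b) The union of the short orbits of $H^*$ is $W_{\ell+1}=W$, which gives
the second assertion. Taking $\sigma=1$ and $\zz=\xx$ above, we get
$H^*=\aut_H^W(\xx)$, and this set contains $\aut_H(\xx[H])$. Conversely,
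$H^*$ preserves $W$ and the letters of $\xx$ on $W$, so it preserves
$\xx[H]$.

(c) Replacing $(H,\xx)$ by $(g^{-1}Hg,\xx^g)$ replaces each $H_i$ by
$g^{-1}H_ig$ and each $W_i$ by $W_i^g$.
\end{proof}

\subsection{Types of tuples}

Let $G\le\sym(\Omega)$ act on a set $\Gamma$ with $m$ elements,
$2\le m\le n$. Tuples from $\Gamma$ may have repeated entries.

\begin{definition}
For $t\in\Gamma^k$, the \emph{type} $c_\xx(t)$ is the $G$-orbit of the pair
$(t,\xx[G_t])$.
\end{definition}

Types have two invariance properties. First, Lemma~\ref{lem:view}(c) gives
\begin{equation}\label{eq:canon}
   c_{\xx^g}(t^g)=c_\xx(t)\qquad(g\in G).
\end{equation}
Second, for a permutation $\pi$ of $\{1,\dots,k\}$, let $t\pi$ be the tuple
$t$ with its entries reordered by $\pi$. The map
$(t,\zz)\mapsto(t\pi,\zz)$ commutes with the action of $G$, so it permutes
the $G$-orbits of such pairs; write $\tau\pi$ for the image of an orbit
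$\tau$. Since $G_{t\pi}=G_t$, we have
\begin{equation}\label{eq:reorder}
   c_\xx(t\pi)=c_\xx(t)\pi .
\end{equation}

We never list the elements of a type. We only need to compare types.

\begin{lemma}[Comparing types]\label{lem:compare}
Given strings $\xx,\xx'$ and tuples $t,t'\in\Gamma^k$, we can test at
polynomial cost whether $c_\xx(t)=c_{\xx'}(t')$.
\end{lemma}

\begin{proof}
Compute $\zz=\xx[G_t]$, its window $W$, and $\zz'=\xx'[G_{t'}]$. The
elements of $G$ taking $t$ to $t'$ form a coset $G_t\sigma$, or there are
none and the types differ. An element of $G_t\sigma$ takes $\zz$ to $\zz'$
exactly if the two views have equally many stars and the element lies in
$\iso_{G_t\sigma}^W(\xx,\zz')$. Apply Lemma~\ref{lem:view}(a).
\end{proof}

\section{Split-or-Orbit}\label{sec:split}

We keep the notation $G,\Gamma,m$ of the previous section.

\subsection{Majority colors}

We extend $c_\xx$ to all tuples $s$ of length less than $k$, including the
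empty tuple $\emptyset$, by downward induction on the length.

\begin{definition}
If $c_\xx(s,v)$ takes one value for more than $3m/4$ of the elements
$v\in\Gamma$, let $c_\xx(s)$ be that value. Otherwise let $c_\xx(s)$ be a
special symbol $\bot$, and say that $s$ \emph{splits} $\xx$. We call
$c_\xx(s)$ the \emph{color} of $s$.
\end{definition}

By the same induction, \eqref{eq:canon} holds for tuples of every length up
to $k$. By Lemma~\ref{lem:compare}, all colors for two strings $\xx,\yy$
can be computed, under a common naming, at cost $n^{O(k)}$.

\subsection{The dichotomy}

\begin{theorem}[Split-or-Orbit]\label{thm:split}
If no tuple splits $\xx$, then the set
\[
   C=\{u\in\Gamma\mid c_\xx(u)=c_\xx(\emptyset)\}
\]
is an orbit of $\aut_G(\xx)$.
\end{theorem}

\begin{proof}
Write $c=c_\xx$. The symbol $\bot$ does not occur, so $\tau=c(\emptyset)$ is
a type. Call a tuple \emph{generic} if its color is $\tau$. If $s$ is
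generic of length less than $k$, then $(s,v)$ is generic for more than
$3m/4$ elements $v$. In particular, $s$ extends to a generic $k$-tuple.

\mn
\emph{Claim 1: $\tau\pi=\tau$ for every permutation $\pi$ of
$\{1,\dots,k\}$.}
It suffices to consider $\pi=(i,i+1)$. The identity $c(s\pi)=c(s)\pi$ holds
for tuples of length $k$ by~\eqref{eq:reorder}. It passes down to every
length at least $i+1$, because at those lengths $(s,v)\pi=(s\pi,v)$, and
applying $\pi$ to all votes applies $\pi$ to the winner.

Take a generic tuple $s$ of length $i-1$. The set of pairs $(u,v)$ for which
$(s,u,v)$ is generic has more than $(3m/4)^2>m^2/2$ elements, so it meets
its own transpose. For a pair in the intersection,
\[
   \tau=c(s,v,u)=c(s,u,v)\pi=\tau\pi .
\]

\mn
\emph{Claim 2: a generic $k$-tuple has distinct entries.}
All generic $k$-tuples lie in one $G$-orbit. So if one of them had equal
entries in places $i<j$, all of them would. But when we build a generic
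tuple entry by entry, there are more than $3m/4>1$ choices for the $j$-th
entry, and we can avoid the $i$-th.

\mn
\emph{Claim 3: the entries of a generic $k$-tuple $t$ lie in one orbit of
$\aut_G(\xx)$.}
Let $T$ be the set of entries, let $\zz=\xx[G_t]$, and let $\Delta$ be the
set of starred positions of $\zz$. The group
\[
   H=\{g\in G\mid T^g=T\text{ and }\zz^g=\zz\}
\]
acts on $T$ and on $\Delta$. By Claim~1, for each $\pi$ some element of $G$
takes $(t,\zz)$ to $(t\pi,\zz)$. With Claim~2, this shows that $|T|=k$ and
that $H$ induces $\sym(T)$. Moreover $H_{(T)}=\aut_{G_t}(\zz)$, so by
Lemma~\ref{lem:view}(b) either $\Delta$ is empty or $H_{(T)}$ is transitive
on it. By Lemma~\ref{lem:key}, $H_{(\Delta)}$ is transitive on $T$. Its
elements respect the letters of $\xx$ outside $\Delta$, where $\xx$ and
$\zz$ agree, and they fix every position in $\Delta$. Hence
$H_{(\Delta)}\le\aut_G(\xx)$, proving the claim.

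\medskip
Now let $u\in C$. For more than $3m/4$ elements $v$ the pair $(u,v)$ is
generic, and so extends to a generic $k$-tuple. By Claim~3 the
$\aut_G(\xx)$-orbit of $u$ has more than $3m/4$ elements. There is only one
orbit of that size, so it contains $C$. Finally, $C$ is nonempty, and it is
$\aut_G(\xx)$-invariant by~\eqref{eq:canon}.
\end{proof}

\section{The Master Algorithm}\label{sec:master}

\subsection{Descent through covers}

\noindent
{\sf Procedure Descend}$(G,\Gamma,\xx,\yy)$

\smallskip\noindent
Input: a group $G\le\sym(\Omega)$, a cover $\Gamma$ for $G$, and strings
$\xx,\yy$\\
Output: ``accept'' if $\iso_G(\xx,\yy)\ne\emptyset$, ``reject'' otherwise

\begin{enumerate}
\item\label{l:base} {\bf if} $G$ has no long orbit {\bf then} decide by the
Chain Rule, {\bf exit}
\item\label{l:orbit} replace $\Gamma$ by a $G$-orbit in $\Gamma$ that is a
cover; put $m=|\Gamma|$ \quad (: Lemma~\ref{lem:inherit}(b); $m\ge2$ :)
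\item\label{l:colors} compute the colors $c_\xx$ and $c_\yy$ with respect to
$G$ and $\Gamma$
\item\label{l:split} {\bf if} some tuple splits $\xx$ {\bf then} fix one such
tuple $s$ \quad (: split :)\\
\hspace*{1em}{\bf for} each tuple $s'$ of the same length, compute
\[
  Q(s')=\{g\in G\mid s^g=s'\text{ and }
        c_\xx(s,v)=c_\yy(s',v^g)\text{ for all }v\in\Gamma\}
\]
\hspace*{2em}{\bf if} $Q(s')$ is nonempty, say $Q(s')=H\sigma$, {\bf then}
call {\sf Descend}$(H,\Gamma,\xx,\yy^{\sigma^{-1}})$\\
\hspace*{1em}accept if one of these calls accepts, otherwise reject
\item\label{l:free} {\bf else} pick $u,u'\in\Gamma$ with
$c_\xx(u)=c_\yy(u')=c_\xx(\emptyset)$ \quad (: free step :)\\
\hspace*{1em}{\bf if} there is no such $u'$ {\bf then} reject, {\bf exit}\\
\hspace*{1em}find $\sigma\in G$ with $u^\sigma=u'$ and {\bf return}
{\sf Descend}$(G_u,\Gamma,\xx,\yy^{\sigma^{-1}})$
\end{enumerate}

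\begin{proposition}\label{prop:descend}
{\sf Procedure Descend} is correct and has cost $n^{O(k\log n)}$.
\end{proposition}

\begin{proof}
\emph{Correctness.} By Lemma~\ref{lem:inherit}(a), each recursive call
receives a cover. By~\eqref{eq:shift}, it tests whether a certain coset in
$G$ contains an isomorphism. So we must show that if some $g\in G$ has
$\xx^g=\yy$, then one of the tested cosets contains an isomorphism.

On line~\ref{l:split}, we have $g\in Q(s^g)$ by~\eqref{eq:canon}. On
line~\ref{l:free}, \eqref{eq:canon} shows that $u^g$ is a valid choice for
$u'$, so the procedure does not reject there. Whichever $u'$ it picks, the
point $w=(u')^{g^{-1}}$ satisfies $c_\xx(w)=c_\xx(\emptyset)$. By
Theorem~\ref{thm:split}, some $a\in\aut_G(\xx)$ takes $u$ to $w$. Then $ag$
is an isomorphism taking $u$ to $u'$, so it lies in $G_u\sigma$.

\mn
\emph{Cost of one call.} Line~\ref{l:colors} has cost $n^{O(k)}$. To compute
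$Q(s')$, find $\rho\in G$ with $s^\rho=s'$; if there is none, $Q(s')$ is
empty. Solve the instance on $\Gamma$ given by the group induced by $G_s$
and the two strings
\[
   v\mapsto c_\xx(s,v),\qquad v\mapsto c_\yy(s',v^\rho).
\]
This is a small call, because $m\le n/2$. The preimage of the answer in
$G_s$, multiplied by $\rho$, is $Q(s')$. Thus one call of {\sf Descend},
without its descendants, has cost $n^{O(k)}$.

\mn
\emph{Number of calls.} If $Q(s')=H\sigma$, then $H$ preserves the first of
the two strings just displayed. Since $s$ splits $\xx$, the orbits of $H$ on
$\Gamma$ have length at most $3m/4$. The orbits of $G_u$ on $\Gamma$ have
length at most $m-1$. So line~\ref{l:split} makes at most $n^k$ calls, in
which line~\ref{l:orbit}, if reached, reduces $m$ to at most $3m/4$. And
line~\ref{l:free} makes at most one call, in which it reduces $m$ by at
least one. A path in the recursion tree therefore has at most $n$ nodes, of
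which at most $\log_{4/3}n$ branch. The tree has at most
$n\cdot n^{k\log_{4/3}n}$ nodes.
\end{proof}

\subsection{The main procedure}

\noindent
{\sf Procedure String-Isomorphism}$(G,\xx,\yy)$

\smallskip\noindent
Input: an instance of degree $n\ge2$\\
Output: ``accept'' if $\iso_G(\xx,\yy)\ne\emptyset$, ``reject'' otherwise

\begin{enumerate}
\item\label{m:view} compute the window $W$ of $\xx[G]$ and the set
$Q=\iso_G^W(\xx,\yy)$ \quad (: Lemma~\ref{lem:view}(a) :)\\
{\bf if} $Q=\emptyset$ {\bf then} reject, {\bf exit};\quad
{\bf if} $W=\Omega$ {\bf then} accept, {\bf exit}
\item\label{m:restrict} write $Q=G^*\sigma$; replace the instance by the
restriction of $(G^*,\xx,\yy^{\sigma^{-1}})$ to $\Omega\setminus W$\\
(: $G$ is now transitive; $\Omega$, $n$ and $k$ refer to the new instance :)
\item\label{m:giant} {\bf if} $G$ is a giant {\bf then} decide directly,
{\bf exit}
\item\label{m:cover} find a tuple $s$ and a cover $\Gamma$ for $G_s$
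\quad (: Lemma~\ref{lem:cover} :)\\
call {\sf Descend}$(G_s,\Gamma,\xx,\yy^{\rho^{-1}})$ for each coset
$G_s\rho$ in $G$\\
accept if one of these calls accepts, otherwise reject
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:halving}]
Lines~\ref{m:view} and~\ref{m:restrict} have polynomial cost. They preserve
the answer by~\eqref{eq:shift}, since
$\iso_G(\xx,\yy)=\iso_Q^{\Omega\setminus W}(\xx,\yy)$. By
Lemma~\ref{lem:view}(b), the new group is transitive and the new degree is
at least $2$. Small calls for the new instance are small for the old one.

On line~\ref{m:giant}, giants are recognized by testing the $3$-cycles for
membership. If some letter occurs a different number of times in $\xx$ and
in $\yy$, reject. Otherwise find $\rho\in\sym(\Omega)$ with $\xx^\rho=\yy$.
Accept if $\rho\in G$. If $\rho\notin G$, then $G=\alt(\Omega)$ and $\rho$
is odd, and the parity can be corrected exactly if $\xx$ has a repeated
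letter.

On line~\ref{m:cover}, the cosets of $G_s$ correspond to the at most $n^k$
images of $s$. Correctness and the cost bound now follow
from~\eqref{eq:shift} and Proposition~\ref{prop:descend}.
\end{proof}

\subsection{Cost analysis and consequences}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $F(n)\ge1$ be the worst-case time to solve an instance of degree at most
$n$. Degree $1$ is trivial. Proposition~\ref{prop:decide},
Theorem~\ref{thm:halving} and~\eqref{eq:k} give
\[
   F(n)\le\exp\bigl(O((\log n)^4)\bigr)\,F(\lfloor n/2\rfloor)
   \qquad(n\ge2),
\]
and therefore $F(n)\le\exp(O((\log n)^5))$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:gi} and~\ref{cor:orbits}]
We use the standard reductions. For graphs on a vertex set $V$, let
$\sym(V)$ act on $V\times V$ and take the adjacency matrices as strings.

For cosets $G\sigma$ and $H\rho$ on $\Omega$, let $G\times H$ act on
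$\Omega\times\Omega$ coordinatewise. The pair $(g,h)$ takes the diagonal to
the graph of the permutation $g^{-1}h$, and $g\sigma=h\rho$ holds exactly if
$g^{-1}h=\sigma\rho^{-1}$. So take as strings the indicator functions of the
diagonal and of the graph of $\sigma\rho^{-1}$.

If the orbits of $G$ have length at most $b$, apply the Chain Rule and solve
each of the resulting instances by Theorem~\ref{thm:main}. For colored
graphs, identify the corresponding color classes, rejecting if their sizes
differ. Then use the product of the symmetric groups of the classes, whose
orbits on $V\times V$ have length at most $b^2$.
\end{proof}

\section{Concluding remarks}

\subsection{Why no structure theory is needed}

In~\cite{babai} the auxiliary set $\Gamma$ carries a giant action, so that
structures on it can be aligned directly; Cameron's theorem supplies such a
set. Here we only require $|\Gamma|\le n/2$ and leave the alignment to the
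recursion, so any action will do. Johnson graphs need no separate treatment
because the free step may be taken up to $m$ times in a row. Nor do local
automorphisms have to be aggregated: the proof of Theorem~\ref{thm:split}
uses their existence, but {\sf Descend} never constructs them.

\subsection{The exponent}

Of the five logarithmic factors in the exponent, two come from $k$, one from
the $n$ choices for each individualized point, one from shrinking the cover,
and one from halving the degree. We leave open whether an argument of
comparable length can reach the bounds of~\cite{helfgott} or~\cite{hj}.

\end{document}
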